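\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}_2}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Cone}{\operatorname{Cone}}

\begin{document}

\title{AF-Embeddings of Nuclear $C^*$-Algebras: Reduction to the Simple Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every separable nuclear quasidiagonal $C^*$-algebra is AF-embeddable if and only if every unital simple separable nuclear $C^*$-algebra with a unique trace is AF-embeddable. The Universal Coefficient Theorem is not assumed. The embedding is assembled along a chain of ideals, by means of an infinite tensor product of $C^*$-correspondences.
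\end{abstract}

\section*{Introduction}

The study of subalgebras of AF-algebras began with the embedding of the irrational rotation algebras in \cite{PV}. Such subalgebras are exact and quasidiagonal, and Blackadar and Kirchberg asked whether every separable nuclear quasidiagonal $C^*$-algebra is one of them \cite[Question 7.3.3]{BK}. The answer is yes for crossed products $C(X) \rtimes \mathbb{Z}$ \cite{Pimsner}, graph algebras \cite{SchGraph}, cones \cite{Ozawa}, and traceless algebras \cite{GabeAF}. It is also yes for algebras which have a faithful trace and satisfy the Universal Coefficient Theorem (UCT) \cite{SchAF, TWW}. The survey \cite{SchSurvey} describes the present state of the problem.

Two difficulties separate these results from a general theorem. One is the UCT. The other is that a quasidiagonal algebra may have an infinite, even densely ordered, family of ideals, each carrying a trace which is infinite on the larger ones. The second difficulty does not arise for simple algebras. The UCT problem is known to reduce to simple algebras \cite{Dadarlat}, but no such reduction has been available for the embedding problem; compare the discussion of quasidiagonality in \cite{Goldbring}. We give one here.

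\begin{theorem}\label{Main}
The following statements are equivalent:
\begin{enumerate}
  \item every separable nuclear quasidiagonal $C^*$-algebra is AF-embeddable;
  \item every unital simple separable nuclear $C^*$-algebra with a unique tracial state is AF-embeddable;
  \item every unital separable nuclear $C^*$-algebra with a faithful tracial state has a unital trace-preserving embedding into a simple AF-algebra with a unique tracial state.
\end{enumerate}
\end{theorem}

Thus removing the UCT from the embedding theorem of \cite{SchAF}, for simple monotracial algebras alone, would answer the question of Blackadar and Kirchberg in full. Since (2) and (3) do not assume quasidiagonality, a positive answer to their question would in turn remove the UCT from the quasidiagonality theorem of \cite{TWW}. We do not decide whether the three statements hold. Nor do we treat non-nuclear exact algebras, or the question whether stable finiteness implies quasidiagonality.

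The main implication is (2)$\Rightarrow$(1). A quasidiagonal algebra has a chain of ideals with a trace at each jump. As in the work of Spielberg \cite{Spielberg} and of Brown and Dadarlat \cite{BD} on a single extension, each jump carries an obstruction in $KK$-theory. We cannot compute these $KK$-groups. Instead, a measurability argument extracts from (2) a finite dimensionality property, which forces the obstructions to vanish. The jumps are then joined by a construction which allows any order type.

\section*{Nuclear $C^*$-Algebras and $KK$-Theory}

From now on nuclear algebras and AF-algebras are separable, and morphisms are $*$-homomorphisms. Traces are positive, and bounded unless we say otherwise. We write $C^+$ for the unitization, $SC$ for the suspension, $\K$ for the compact operators on a separable Hilbert space $H$, and $\omega$ for a free ultrafilter on $\mathbb{N}$. See \cite{Blackadar} for $KK$-theory and $E$-theory. The two agree when the first variable is nuclear. For an inductive system of separable algebras there is an exact sequence \cite[Chapter 7]{GHT}, natural in $B$,
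\begin{equation}\label{Milnor}
0 \to {\varprojlim}^1 E(C_m, SB) \to E(\varinjlim C_m, B) \to \varprojlim E(C_m, B) \to 0.
\end{equation}
We write $y|C_m$ for the pullback of a class $y$ to $C_m$.

For a countable subfield $G \subseteq \mathbb{R}$, let $D_G$ be the simple unital AF-algebra with ordered $K_0$-group $(G,1)$. Let $\Tr$ denote its unique tracial state, extended to $D_G \otimes \K$ and to positive multipliers. Every unital AF-algebra with a tracial state has a unital trace-preserving morphism to some $D_G$. Classes in $KK$ from an AF-algebra to $D_G$ or to $c_0(D_G)$ are the same as homomorphisms of $K_0$-groups. In particular, a class between algebras of the forms $D_G$ and $c_0(D_G)$ has a left inverse as soon as it is injective on $K_0$. Hence
\[ V(C) = \varinjlim_G E(C, D_G) \]
is a real vector space containing each $E(C, D_G)$. We write $D$ for $D_G$, and enlarge $G$ without comment to accommodate countably many classes or scalars. A finite dimensional representation $\sigma$ of $C$ defines $[\sigma] \in V(C)$ through the inclusion $\mathbb{C} \subseteq D$.

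Every separable $C$ has a \emph{shape system}: it is the limit of separable algebras $C_m$ with surjective semiprojective connecting maps \cite[Theorem 4.3]{Shape}. We use three standard consequences of semiprojectivity \cite[Section 3]{Shape}.
\begin{itemize}
  \item[(S1)] A morphism from $C_{m+1}$ to an AF-algebra $\overline{\bigcup F_k}$ becomes homotopic on $C_m$ to a morphism into one of the finite dimensional algebras $F_k$.
  \item[(S2)] There are a finite subset of $C_{m+1}$ and $\varepsilon > 0$ such that any two morphisms which are $\varepsilon$-close on this set become homotopic on $C_m$.
  \item[(S3)] A morphism $C \to D_\omega$ into the norm ultrapower is represented on each $C_m$ by a sequence of morphisms $C_m \to D$.
\end{itemize}

The parts of the next theorem are due, in order, to Kirchberg \cite{Kirchberg}, Kirchberg and Phillips \cite{KP}, and Blanchard \cite{Blanchard}.

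\begin{theorem}\label{Embedding}
Let $T$ be a unital nuclear $C^*$-algebra.
\begin{enumerate}
  \item There are unital completely positive maps $T \to M_{2^\infty} \to T$ whose composition is the identity.
  \item $T$ embeds unitally in $\OO$ as the range of a conditional expectation. Any two unital embeddings $T \to \OO$ are approximately unitarily equivalent.
  \item If $T$ is a continuous field over a compact metrizable space $Z$, there is a unital $C(Z)$-linear embedding $T \to C(Z, \OO)$.
\end{enumerate}
\end{theorem}

The following results of Schafhauser are \cite[Theorem A]{SchAF} and \cite[Theorem 3.2]{SchSurvey}. The second does not require the UCT. Let $J_D \subseteq D_\omega$ be the trace-kernel ideal.

\begin{theorem}\label{Tracial}
Let $C$ be unital and nuclear with a faithful tracial state $\tau$.
\begin{enumerate}
  \item If $C$ satisfies the UCT, it has a unital trace-preserving embedding into some $D$.
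  \item Let $\psi: C \to D_\omega$ be a unital trace-preserving morphism. If $\kappa \in KK(C, J_D)$ annihilates $[1_C]$, there is a unital morphism $\varphi: C \to D_\omega$ which agrees with $\psi$ modulo $J_D$ and has $[\varphi, \psi] = \kappa$. It is unique up to unitary equivalence.
\end{enumerate}
\end{theorem}

Recall also that, by Connes' theorem, two unital morphisms from a nuclear algebra to $D$ with the same trace are approximately unitarily equivalent in $\|\cdot\|_2$. Two such morphisms to $D_\omega$ are unitarily equivalent modulo $J_D$ (see \cite[Section 3]{SchSurvey}).

Finally, we need four facts about purely infinite algebras.
\begin{itemize}
  \item[(P1)] Let $\mathcal{F}$ be the closure of $\{x \in M(D \otimes \K) : \Tr(x^*x) < \infty\}$. Then $\mathcal{F}/(D \otimes \K)$ is simple and purely infinite. So is $M(N)/N$ for every non-unital hereditary subalgebra $N \subseteq D$ \cite{Lin88, Lin91, Zhang}.
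  \item[(P2)] If $C$ is nuclear and $B$ is unital, separable, simple and purely infinite, every class in $KK(C,B)$ is represented by an embedding \cite[Theorem A]{GabeO}.
  \item[(P3)] If $B$ is unital, simple and purely infinite and $\rho$ is a state on $B$, then $b \mapsto \rho(b)1$ is a point-norm limit of maps $b \mapsto t^*bt$, with $t \in B$ an isometry \cite[Section 1]{KP}.
  \item[(P4)] If a unital nuclear algebra $C$ acts faithfully and unitally on $H$ with $C \cap \K = 0$, the Toeplitz--Pimsner algebra of $H \otimes C$ is nuclear, simple and purely infinite \cite{Kumjian}.
\end{itemize}

\section*{Traces and $K$-Homology}

\begin{lemma}\label{Simple}
A unital nuclear $C^*$-algebra $C$ with a faithful tracial state $\tau$ has a unital trace-preserving embedding into a simple nuclear $C^*$-algebra with a unique tracial state.
\end{lemma}

\begin{proof}
Give the unitization of $C \otimes C_0(0,1]$ the tracial state induced by $\tau$ and Lebesgue measure, and embed it in $D$ by Theorem \ref{Tracial}(1). Let $N \subseteq D$ be the hereditary subalgebra generated by the cone. Then $N$ is non-unital, and we obtain a unital trace-preserving embedding $C \subseteq M(N)$. Multiplying by $1 - g$, for $g$ in an approximate unit of $C_0(0,1]$, shows that $C \cap N = 0$. So $C$ embeds in $Q = M(N)/N$.

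We claim there is an isometry $s \in Q$ with $s^*cs = \tau(c)1$ for $c \in C$. Extend $\tau$ to a state $\rho$ on $Q$. Fix self-adjoint elements $c_i$ with dense span in $C$, and isometries $v_k \in Q$ with orthogonal ranges. By (P3), choose isometries $t_n \in Q$ inductively so that
\[ \|t_n^*c_it_n - \tau(c_i)\| < 1/n \quad \text{and} \quad \|t_{n+1}^*c_it_n\| < 1/n \qquad (i \leq n). \]
To get the second inequality, replace $t_n$ by $t_nv_k$ for large $k$ before choosing $t_{n+1}$. This preserves the earlier inequalities and makes $\rho(c_it_nt_n^*c_i)$ as small as we like.

Lift $t_n$ to a contraction $\tilde{t}_n \in M(N)$. Take an approximate unit of $N$ with $e_{n+1}e_n = e_n$, and put $g_n = (e_n - e_{n-1})^{1/4}$. Choose it so that the lifted inequalities hold after multiplication by $1 - e_{n-1}$, and so that $g_n$ commutes to within $2^{-n}$ with $c_i$ and $\tilde{t}_i$ for $i \leq n+1$. The sum $\tilde{s} = \sum g_n \tilde{t}_n g_n$ converges strictly. Since $g_mg_n = 0$ for $|m-n| > 1$, we have $\tilde{s}^*c_i\tilde{s} \equiv \tau(c_i)\sum g_n^4 \equiv \tau(c_i)$ modulo $N$. This proves the claim.

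The isometries $sv_k$ define a Toeplitz representation of $L^2(C,\tau)^{\oplus \infty} \otimes C$. By (P4), they generate with $C$ a simple purely infinite nuclear subalgebra of $Q$. Let $C' \subseteq M(N)$ be its preimage. Then $C'$ is nuclear. The ideal $N$ is simple, essential and monotracial, and the quotient is simple and traceless. So $C'$ has a unique tracial state, which is faithful and extends $\tau$, and every non-zero element of $C$ is full in $C'$. The limit of $C \subseteq C' \subseteq C'' \subseteq \cdots$ is the required algebra.
\end{proof}

\emph{For the rest of this section, assume statement (2) of Theorem \ref{Main}, and let $C$ be any nuclear $C^*$-algebra, with shape system $(C_m)$.}

\begin{lemma}\label{Class}
Every trace $\tau$ on $C$ equals $\Tr \circ j$ for some morphism $j: C \to D \otimes \K$. The class of $j$ in $V(C)$ depends only on $\tau$.
\end{lemma}

\begin{proof}
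After scaling, unitizing and passing to a quotient, we may assume $\tau$ is a faithful state. By Lemma \ref{Simple}, $C$ embeds in a simple monotracial nuclear algebra. By (2), that algebra embeds unitally in an AF-algebra, and hence in some $D$. This proves existence. If $\|\tau\| \leq 1$, we may take $j$ with values in $D$.

Let $\varphi$ and $\psi$ both induce $\tau$, and put $y = [\varphi] - [\psi]$. Their ranges generate hereditary subalgebras on which $\Tr$ is bounded. These are AF, and map into some $M_n(D)$ by morphisms which agree with the inclusions on $K_0$. After unitizing and rescaling, we may therefore assume $\varphi, \psi: C \to D$ are unital.

We first show that $y$ vanishes in $\mathcal{F}$. Let $(a_i)$ be dense in the unit ball of $C$, and let $\delta_n$ decrease rapidly to zero. Choose unitaries $u_n$ in a dense increasing union of finite dimensional subalgebras of $D$ such that $\|u_n\varphi(a_i)u_n^* - \psi(a_i)\|_2 \leq \delta_n$ for $i \leq n$. Put $w_n = u_{n+1}u_n^*$.

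Let $\arg_t$ be the branch of the argument with values in $[t, t+2\pi)$. For $\lambda, \mu \in \mathbb{T}$, the mean of $|\arg_t \lambda - \arg_t \mu|^2$ over $t \in [0,2\pi)$ is at most $\pi^2|\lambda - \mu|$. Expanding in the spectral projections of $w_n$ and using Cauchy--Schwarz, the mean of $\|[\arg_t w_n, b]\|_2^2$ is at most $\pi^2\|b\|_2\|[w_n,b]\|_2$. So $w_n = e^{ih_n}$ for a self-adjoint $h_n \in D$ with
\[ \|h_n\| \leq 4\pi \quad \text{and} \quad \sum_{i \leq n}\|[h_n, \psi(a_i)]\|_2^2 \leq 2\pi^2n\delta_n. \]
For $0 \leq s \leq 1$, put $\varphi_{n+s} = \Ad(e^{ish_n}u_n) \circ \varphi$. For suitable $\delta_n$ we have $\|\varphi_{n+s}(a_i) - \psi(a_i)\|_2 \leq 2^{-n}$ when $i \leq n$. Hence the morphisms
\[ \Phi_s = \bigoplus_{n \geq 1} \varphi_{n+s} \quad \text{and} \quad \Psi = \bigoplus_{n \geq 1} \psi \]
from $C$ to $M(D \otimes \K)$ agree modulo $\mathcal{F}$, and $s \mapsto \Phi_s$ is norm continuous. In $KK(C, \mathcal{F}_0)$, for a sufficiently large separable algebra $D \otimes \K \subseteq \mathcal{F}_0 \subseteq \mathcal{F}$, this gives
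\[ [\Phi_1, \Psi] = [\Phi_0, \Psi] = y + [\Phi_1, \Psi]. \]
So $y$ vanishes there.

By (P1), we may enlarge $\mathcal{F}_0$ so that $B_0 = \mathcal{F}_0/(D \otimes \K)$ is simple and purely infinite and $\mathcal{F}_0$ contains a projection $e \notin D \otimes \K$ of finite trace. By exactness, $y$ is the boundary of a class in $KK(SC, B_0)$. By (P2), this class is represented by an embedding of $SC$ in the corner of $B_0$ defined by $e$. Taking the preimage in $e\mathcal{F}_0e$ gives an extension
\[ 0 \to e(D \otimes \K)e \to B \to SC \to 0 \]
whose class is $y$. The algebra $B$ is nuclear and $\Tr$ is bounded on it, so there is a trace-preserving morphism $B \to D_{G'} \otimes \K$. Its restriction to the ideal is injective on $K_0$, so has a left inverse in $KK$. Thus the inclusion of the ideal in $B$ has a left inverse, and $y = 0$.
\end{proof}

We write $[\tau] \in V(C)$ for this class. It is natural in $C$, additive, and positively homogeneous. The next lemma is our substitute for the UCT. Shape systems are used in a related way in \cite{CS}.

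\begin{lemma}\label{Bounded}
For every $m$ there is $m' > m$ such that the classes $([\sigma]|C_m)/\dim \sigma$, for finite dimensional representations $\sigma$ of $C_{m'}$, lie in a bounded subset of a finite dimensional subspace of $V(C_m)$.
\end{lemma}

\begin{proof}
Let $x$ be a linear functional on $V(C_m)$. Abbreviate $x([\sigma]|C_m)$ to $x(\sigma)$, and similarly for morphisms and traces. We claim that $x(\sigma_n)/d_n$ is bounded whenever $\sigma_n: C_{m_n} \to M_{d_n}$ are representations and $m+2 \leq m_n \to \infty$.

The claim implies the lemma. Indeed, if the span were infinite dimensional for every $m'$, we could choose the classes $[\sigma_n]|C_m$ linearly independent and prescribe $x$ freely on them. Once the span is finite dimensional, apply the claim to its coordinate functionals.

If the claim fails, we may assume $|x(\sigma_n)| \geq 4^nd_n$. Let $B \subseteq \prod M_{d_n}$ be generated by $\bigoplus M_{d_n}$ and the image of $C_{m+2}$ under $(\sigma_n)$. Since $m_n \to \infty$, the algebra $B/\bigoplus M_{d_n}$ is a quotient of $C$. So $B$ is nuclear. For $S \subseteq \mathbb{N}$, put
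\[ \tau_S = \sum_{n \in S} 2^{-n}\operatorname{tr}_{d_n} \quad \text{and} \quad f(S) = x(\tau_S), \]
where $\operatorname{tr}_{d_n}$ is the normalized trace of the $n$th coordinate of $B$. By Lemma \ref{Class}, $f$ is finitely additive, and $|f(\{n\})| \geq 2^n$.

The function $f$ is Borel on $2^{\mathbb{N}}$. To see this, call the following data a \emph{witness} for $S$:
\begin{itemize}
  \item matrix units for an increasing sequence of unital finite dimensional subalgebras $F_k \subseteq \OO$, with compatible tracial states defining a trace $t$ on $F = \overline{\bigcup F_k}$;
  \item a morphism $j: B \to \OO$ with range in $F$ and $t \circ j = \tau_S$;
  \item a homotopy within $F$ from the pullback of $j$ to $C_{m+1}$ to a morphism $\rho$ into some $F_k$.
\end{itemize}
These data range over a Polish space. The conditions on them and on $S$ are Borel, since they can be tested by approximating countably many elements by rational combinations of matrix units. Every $S$ has a witness, by Lemma \ref{Class} and (S1). For any witness, Lemma \ref{Class} gives $f(S) = \sum_i t(p_i)x(\rho_i)$. Here $\rho_i$ is the component of $\rho$ in the $i$th simple summand of $F_k$, and $p_i$ is a minimal projection there. By (S2), $x(\rho_i)$ is a locally constant function of $\rho_i$. Hence the graph of $f$ is analytic, and $f$ is Borel.

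It follows that some set $\{S : |f(S)| \leq R\}$ has positive Haar measure. For all large $n$, this set meets its image under flipping the $n$th coordinate. Then $|f(\{n\})| \leq 2R$, a contradiction.
\end{proof}

\begin{lemma}\label{Continuous}
If a bounded sequence of traces $\tau_n$ on $C$ converges weak$^*$ to $\tau$, then $[\tau]|C_m \in \spn_n [\tau_n]|C_m$ for every $m$.
\end{lemma}

\begin{proof}
It suffices to show that $\lim_\omega x(\tau_n) = x(\tau)$ for each linear functional $x$ on $V(C_m)$. Rescale the traces, extend them to states on $C^+$, and average each with $\sum 2^{-n}\tau_n$. We may then assume they are states on a quotient $\bar{C}$ of $C^+$ on which $\tau$ is faithful. Choose unital morphisms $j_n, j: \bar{C} \to D$ inducing them. Let $\varphi = (j_n)$ and $\psi = (j)$ be the resulting morphisms to $D_\omega$. After conjugating the $j_n$, these agree modulo $J_D$.

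Fix $N \geq 1$. Theorem \ref{Tracial}(2) gives $\varphi_N: \bar{C} \to D_\omega$ with $[\varphi_N, \psi] = N[\varphi, \psi]$. Its uniqueness statement, applied to $M_N(D)$, shows that $\varphi_N \oplus \psi^{\oplus (N-1)}$ is unitarily equivalent to $\varphi^{\oplus N}$. Take $m'$ from Lemma \ref{Bounded}, and use (S3) to represent $\varphi_N$ by morphisms $\rho_n: C_{m'+1} \to D$. By (S2), for $\omega$-almost every $n$,
\[ x(\rho_n) + (N-1)x(\tau) = Nx(\tau_n). \]
By (S1), $[\rho_n]|C_{m'}$ is a non-negative combination, of total weight at most one, of classes $[\sigma]/\dim \sigma$. So $|x(\rho_n)| \leq R$ for a constant $R$ independent of $n$ and $N$. Hence $\lim_\omega |x(\tau_n) - x(\tau)| \leq (R + |x(\tau)|)/N$ for every $N$.
\end{proof}

The \emph{components} of a class in $KK(C, c_0(D))$ are its images in $KK(C,D)$ under the coordinate maps.

\begin{lemma}\label{Sequences}
Let $(B_m)$ be any inductive system of separable algebras whose limit is identified with $C$ by an $E$-equivalence.
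\begin{enumerate}
  \item A class in $KK(C, c_0(D))$ whose components vanish is zero.
  \item A class in $V(C)$ which vanishes on every $B_m$ is zero.
  \item Let $y_i \in V(C)$, and suppose that for each $m$ we have $y_i|B_m = 0$ for all large $i$. Then the $y_i$ are the components of a class in $KK(C, c_0(D))$.
  \item Let $y_i \in V(C)$ be any sequence and $\prec$ any total order on $\mathbb{N}$. Then there are $y_i' \in y_i + \spn\{y_l : l \succ i\}$ which are the components of a class in $KK(C, c_0(D))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a class \emph{phantom} if it satisfies the hypothesis of (2) for some such system. Phantom classes vanish on $K$-theory. We first prove (3) and (4) up to phantom errors in the components.

In (3), the $y_i$ define compatible finite sums in the groups $E(B_m, c_0(D))$, and these lift to $C$ by \eqref{Milnor}.

For (4), use Bott periodicity to represent $y_i$ by a completely positive contractive asymptotic morphism $\varphi^i: S^2C \to C_b([0,\infty), D \otimes \K)$. After shifting the parameters, $(\varphi^i)_i$ is multiplicative modulo the contractible algebra $P = \bigoplus_i C_0([0,\infty), D \otimes \K)$. It therefore defines an extension $C'$ of $S^2C$ by $P$. The algebra $C'$ is nuclear and $KK$-equivalent to $C$, and $y_i$ corresponds to a morphism $C' \to D \otimes \K$, namely evaluation of the $i$th coordinate at $0$.

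Let $(C'_m)$ be a shape system for $C'$. By (S1) and Lemma \ref{Bounded}, the classes $y_i|C'_m$ span a finite dimensional space for each $m$. Those which are not in $\spn\{y_l|C'_m : l \succ i\}$ are linearly independent, so are finite in number. Hence we can choose $y_i'$ so that, for each $m$, all but finitely many vanish on $C'_m$. Now apply what we have proved of (3).

For (1), represent the class by an extension
\[ 0 \to c_0(D) \otimes \K \to B \to SC \to 0. \]
Since the components vanish, the $i$th coordinate map of the ideal extends to a class $y_i \in V(B)$. Apply the weak form of (4) to $B$, with the usual order. The resulting class acts on the $K_0$-group of the ideal by a map of the form
\[ (g_i)_i \mapsto \Big(g_i + \sum_{l > i}\lambda_{il}g_l\Big)_i, \]
which is injective on finitely supported sequences. So the inclusion of the ideal has a left inverse in $KK$, and the class of the extension is zero.

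For (2), the class $y$ comes by \eqref{Milnor} from a sequence $u_m \in E(B_m, SD)$. Placing $u_m$ in the $m$th summand of $c_0(D)$ gives a class $z \in KK(C, c_0(D))$, whose image under the diagonal embedding $c_0(D) \to D \otimes \K$ is $y$. Each component of $z$ comes from a sequence with at most one non-zero term, and such sequences vanish in ${\varprojlim}^1$. By (1), $z = 0$, so $y = 0$. This also removes the errors from (3) and (4).
\end{proof}

\begin{lemma}\label{Closed}
Let $\tau_n \to \tau$ be as in Lemma \ref{Continuous}, and let $g: B \to C$ be a morphism with $B$ nuclear. If $g^*[\tau_n] = 0$ for all $n$, then $g^*[\tau] = 0$.
\end{lemma}

\begin{proof}
Choose $y_i \in \spn_n[\tau_n]$ so that $[\tau] - y_i$ vanishes on $C_i$. By Lemma \ref{Sequences}(3), these differences are the components of a class $w$. Every component of $g^*w$ equals $g^*[\tau]$. Let $\delta \in KK(c_0(D), c_0(D))$ act on $K_0$ by $(g_i) \mapsto (g_i - g_{i+1})$. Then $\delta$ is invertible and $\delta \circ g^*w$ has zero components. So $g^*w = 0$ by Lemma \ref{Sequences}(1).
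\end{proof}

\section*{Bridges}

The results of this section are unconditional. Fix a nuclear algebra $A$ and a compact subset of its unit ball with dense span. For morphisms $\varphi$ and $\psi$ on $A$, let $d(\varphi, \psi)$ be the maximum of $\|\varphi(a) - \psi(a)\|$ over this set. This metric induces the point-norm topology.

Let $T$ be unital and nuclear, and let $\theta, \theta': A \to T$ be morphisms. A \emph{bridge} from $\theta$ to $\theta'$ over $T$ consists of
\begin{itemize}
  \item a $C^*$-algebra $T + L$ containing $T$ unitally, in which $L$ is an AF ideal;
  \item a conditional expectation $\mathbb{E}: T + L \to T$ and a positive contraction $e \in L$ with $\mathbb{E}(e) = 1$;
  \item a morphism $\pi: A \to T + L$ with $(\pi - \theta)(A) \subseteq L$ and $\mathbb{E} \circ \pi = \theta'$.
\end{itemize}
Its \emph{size} is $d(\pi, \theta)$. A bridge from $0$ to an injective morphism embeds $A$ in $L$.

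There is always a bridge of size zero from $\theta$ to itself. Indeed, dilate the first map in Theorem \ref{Embedding}(1) to a unital morphism $T \to M(M_{2^\infty} \otimes \K)$ \cite{Kasparov}. Take $L = M_{2^\infty} \otimes \K$, $e = 1 \otimes e_{11}$ and $\pi = \theta$. Let $\mathbb{E}$ be compression by $e$ followed by the second map.

The next theorem composes infinitely many bridges. For $Z = [0,1]$, it recovers Ozawa's embedding of cones \cite{Ozawa}. By a \emph{gap} of a compact set $Z \subseteq \mathbb{R}$ we mean a bounded component of its complement.

\begin{theorem}\label{Assembly}
Let $Z \subseteq \mathbb{R}$ be compact, and let $\theta_z: A \to T$ be a point-norm continuous family of morphisms indexed by $Z$. Suppose that for each gap $(u,v)$ we are given a bridge from $\theta_v$ to $\theta_u$ of size at most $r$. Suppose also that, for each $\varepsilon > 0$, only finitely many have size at least $\varepsilon$. Then there is a bridge from $\theta_{\max Z}$ to $\theta_{\min Z}$ of size at most $r + \sup_z d(\theta_z, \theta_{\max Z})$.
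\end{theorem}

\begin{proof}
Let $S$ consist of the gaps, together with the points of a countable dense subset of $Z$ containing $\max Z$ and $\min Z$. It is totally ordered by position in $\mathbb{R}$. Write $s^- \leq s^+$ for the endpoints of $s \in S$. For each $s$ we have a bridge $(L_s, \mathbb{E}_s, e_s, \pi_s)$ from $\theta_{s^+}$ to $\theta_{s^-}$, which we take to have size zero when $s$ is a point.

Let $X_s$ be the Hilbert $T$-module obtained from $\mathbb{E}_s$ by the GNS construction, with cyclic unit vector $\xi_s$. Then
\[ t\xi_s = \xi_st, \qquad e_s\xi_s = \xi_s, \qquad \pi_s(a)\xi_s = \xi_s\theta_{s^-}(a) \]
for $t \in T$ and $a \in A$. The last identity holds because $\mathbb{E}_s \circ \pi_s$ is multiplicative. So $X_s = \xi_sT \oplus X_s^\circ$, and $T$, $e_s$ and $\pi_s(A)$ respect this decomposition.

For a finite subset of $S$, form the tensor product over $T$ of the corresponding $X_s$, with larger indices on the left. Inserting $\xi_s$ is an isometric bimodule map, since $\xi_s$ is a central unit vector. Let $X$ be the inductive limit and $\Omega = \bigotimes_s \xi_s$. Define $X_{>s}$, $X_{<s}$ and $\Omega_{>s}$ in the same way. Then $X = X_{>s} \otimes X_s \otimes X_{<s}$ for each $s$, and
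\[ X = \Omega T \oplus \bigoplus_{s \in S} Y_s, \qquad Y_s = \Omega_{>s} \otimes X_s^\circ \otimes X_{<s}. \]
Define $\Pi: A \to \mathcal{L}(X)$ to be $\theta_{\min Z}$ on $\Omega T$ and $\pi_s \otimes 1$ on $Y_s$.

For $\eta \in X_{>s}$, let $W_\eta: X_s \otimes X_{<s} \to X$ be the map $\zeta \mapsto \eta \otimes \zeta$. Put
\[ B_s = \overline{\spn}\{W_\eta(l \otimes 1)W_{\eta'}^* : \eta, \eta' \in X_{>s},\ l \in L_s\}. \]
This is a quotient of the algebra of compact operators on the countably generated Hilbert $L_s$-module $X_{>s} \otimes_T L_s$. So it is AF. It is invariant under multiplication by $T$. If $s > s'$, every element of $B_s$ has the form $b \otimes 1$ with $b \in \mathcal{L}(X_{>s'})$, so $B_sB_{s'} \subseteq B_{s'}$. Any finite sum of the $B_s$ is therefore an iterated extension of AF-algebras, and is AF \cite{Brown}. Hence $L = \overline{\sum_s B_s}$ is an AF ideal of $T + L$.

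We claim that $\Pi(a) - \theta_{\max Z}(a) \in L$. It suffices to consider $a$ in the compact set defining $d$. For $l \in L_s$, write $\hat{l} = W_{\Omega_{>s}}(l \otimes 1)W_{\Omega_{>s}}^* \in B_s$. This operator vanishes on $Y_{s'}$ for $s' > s$. Put $k_s = \pi_s(a) - \theta_{s^+}(a)$. On $\Omega T$, and on $Y_{s'}$ for $s' < s$, the operator $\hat{k}_s$ acts as $\theta_{s^-}(a) - \theta_{s^+}(a)$ and $\hat{e}_s$ acts as the identity.

Given $\varepsilon > 0$, choose $\max Z = s_0 > \cdots > s_n = \min Z$ in $S$, including every gap whose bridge has size at least $\varepsilon$. By including all long gaps and enough points, arrange that $z \mapsto \theta_z$ has oscillation less than $\varepsilon$ on each set $Z \cap [s_{i+1}^+, s_i^-]$. Put
\[ b = \theta_{\max Z}(a) + \sum_{i=0}^n \hat{k}_{s_i} + \sum_{i=0}^{n-1}\big(\theta_{s_{i+1}^+}(a) - \theta_{s_i^-}(a)\big)\hat{e}_{s_i}. \]
Then $b \in \theta_{\max Z}(a) + L$, and $b$ is diagonal for the decomposition of $X$. The sums telescope on each summand:
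\begin{itemize}
  \item on $\Omega T$, $b$ equals $\theta_{\min Z}(a)$;
  \item on $Y_{s_i}$, $b$ is within $\varepsilon$ of $\pi_{s_i}(a)$;
  \item on $Y_s$ with $s_{i+1} < s < s_i$, $b$ equals $\theta_{s_{i+1}^+}(a)$, which is within $2\varepsilon$ of $\pi_s(a)$.
\end{itemize}
So $\|\Pi(a) - b\| \leq 2\varepsilon$, proving the claim.

The required bridge consists of $L$, the expectation $\langle \Omega, \cdot\,\Omega \rangle$, the element $\hat{e}_{\max Z}$, and $\Pi$. The bound on its size follows from the definition of $\Pi$.
\end{proof}

We now describe how gaps will be bridged. Represent $T = \OO$ unitally on $H$ with infinite multiplicity, and regard it as a subalgebra of $M(D \otimes \K)$. For an ideal $I \subseteq A$, call $\theta_I: A \to T$ \emph{ample for $I$} if it annihilates $I$ and induces a unital embedding of $(A/I)^+$. Given ideals $K \subseteq I$ and such a $\theta_I$, a \emph{step} for $(K,I)$ is a morphism $\pi: A \to M(D \otimes \K)$ with kernel $K$ which agrees with $\theta_I$ modulo $D \otimes \K$. Its \emph{size} is $d(\pi, \theta_I)$.

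\begin{lemma}\label{Step}
Let $\theta_K$ and $\theta_I$ be ample for ideals $K \subsetneq I$, and let $\pi$ be a step for $(K,I)$. Put $\eta = d(\pi, \theta_I) + d(\theta_I, \theta_K)$. Then there is a bridge from $\theta_I$ to $\theta_K$ over $T$ of size at most $9\eta$.
\end{lemma}

\begin{proof}
The algebra $T + D \otimes \K$ is nuclear. Embed it unitally in a copy $T'$ of $\OO$ with a conditional expectation. Composing this expectation with the quotient map gives a conditional expectation $T' \to T$.

Both $\pi$ and $\theta_K$ induce unital embeddings $(A/K)^+ \to T'$. So there are unitaries $u_n \in T'$, with $u_0 = 1$, such that $\alpha_n = \Ad u_n \circ \pi$ satisfies $d(\alpha_n, \theta_K) \leq 2^{-n}\eta$. Put $w_n = u_{n+1}u_n^*$. Let $R_t \in M_2$ be rotation through $t \in [0,\pi/2]$. The unitaries
\[ (w_n \oplus 1)R_t(w_n^* \oplus 1)R_t^* \]
form a path from $1$ to $w_n \oplus w_n^*$. Conjugation by them moves $\alpha_n \oplus \alpha_n$ by at most $2^{2-n}\eta$, and ends at a morphism with first summand $\alpha_{n+1}$.

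Work in $T'' = T' \otimes M_{2^\infty}$, starting from $\pi \otimes 1$. Perform these conjugations in succession, the $n$th in the corner defined by $e_{11}^{\otimes n}$. They converge, giving a continuous path from $\pi \otimes 1$ to a morphism $\pi'$ which stays within $8\eta$ of $\pi \otimes 1$. Slicing $\pi'$ by the product state defined by $e_{11}$ gives $\theta_K$. So there is a conditional expectation $\mathbb{E}_0: T'' \to T$ with $\mathbb{E}_0 \circ \pi' = \theta_K$.

Theorem \ref{Assembly}, applied to this path, gives a bridge $(L, \mathbb{E}, e, \Pi)$ from $\pi \otimes 1$ to $\pi'$ over $T''$, of size at most $8\eta$. The algebra $D \otimes \K + L$ is an extension of AF-algebras and is invariant under multiplication by $T$. So $(D \otimes \K + L, \mathbb{E}_0 \circ \mathbb{E}, e, \Pi)$ is the required bridge.
\end{proof}

\section*{Proof of Theorem \ref{Main}}

We will use the following facts about absorption. Let $\theta_I$ be ample for $I$. Then $\theta_I$ is an absorbing representation of $A/I$ in $M(D \otimes \K)$ \cite{Kasparov}. Consequently, every class in $KK(A/I, D)$ is represented by a Cuntz pair $(\sigma, \theta_I)$, and likewise with $c_0(D)$ in place of $D$. If a Cuntz pair $(\sigma, \sigma')$ has class zero in $KK(A/I, D)$, then $\sigma \oplus \theta_I$ and $\sigma' \oplus \theta_I$ are approximately unitarily equivalent by unitaries in $1 + D \otimes \K$ \cite[Section 3]{DE}. We identify finite direct sums of $H$ with $H$ by unitaries intertwining $T$.

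\begin{proof}[Proof of Theorem \ref{Main}]
Statement (3) contains (2), and (2) implies (3) by the first paragraph of the proof of Lemma \ref{Class}.

\medskip
\noindent\textbf{(2) implies (1).} Let $A$ be nuclear and quasidiagonal. Choose completely positive contractions $\varphi_n: A \to M_{d_n}$ which are asymptotically multiplicative and asymptotically isometric. They embed $A$ in the norm ultraproduct $M = \prod_\omega M_{d_n}$.

\medskip
\noindent\emph{The chain of ideals.} The algebra $M$ has real rank zero and any two of its projections are comparable, so its ideals are totally ordered. Hence
\[ Z = \{A \cap J : J \text{ is an ideal of } M\} \]
is a chain containing $0$ and $A$, closed under intersections and closed unions. Quotient norms are continuous along monotone sequences of ideals. So $Z$ is compact and metrizable in the weakest topology making the functions $I \mapsto \|a + I\|$ continuous for $a \in A^+$. If $(a_n)$ is dense in the unit ball of $A$, then $I \mapsto -\sum 2^{-n}\|a_n + I\|$ identifies $Z$, with its order, with a compact subset of $\mathbb{R}$. Its gaps correspond to the \emph{jumps}, that is, the pairs $K \subsetneq I$ in $Z$ with no member of $Z$ between them.

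The image of $C(Z, A^+)$ in $\prod_{I \in Z} A^+/I$ is a nuclear continuous field. By Theorem \ref{Embedding}(3), there is a continuous family $\theta_I: A \to T$ with $\theta_I$ ample for $I$. In particular, $\theta_A = 0$ and $\theta_0$ is injective. By Lemma \ref{Step} and Theorem \ref{Assembly}, it suffices to prove two claims.
\begin{itemize}
  \item[(a)] Every jump has a step.
  \item[(b)] For each $\varepsilon > 0$, all but finitely many jumps have a step of size less than $\varepsilon$.
\end{itemize}
Indeed, we can then choose steps whose sizes tend to zero, and $d(\theta_I, \theta_K)$ also tends to zero over the jumps, by uniform continuity. We obtain a bridge from $\theta_A$ to $\theta_0$, which embeds $A$ in an AF-algebra.

\medskip
\noindent\emph{The trace at a jump.} Fix a jump $(K,I)$. Choose $b \in I_+$ and $\delta > 0$ with $(b - \delta)_+ \notin K$. Let $p = (p_n) \in M$ be given by the spectral projections of $\varphi_n(b)$ for $[\delta, \infty)$. Then $\delta p \leq b$ and $(b - \delta)_+ \in pMp$. If $J$ is the ideal of $M$ generated by $p$, it follows that $A \cap J = I$.

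Dividing the unnormalized matrix traces by $\rank p_n$ gives a tracial state on $pMp$. It extends to a densely defined lower semicontinuous trace on $J$. The kernel of this trace is the largest ideal of $M$ not containing $p$, and so meets $A$ in $K$. Its restriction $\tau$ is therefore a densely defined lower semicontinuous trace on $I$ with kernel $K$.

Let $h \in I$ be a strictly positive contraction, and let $I_k$ be the hereditary subalgebra generated by $h_k = (h - 1/k)_+$. Then $\tau$ is bounded on $I_k$. Choose non-zero orthogonal projections $r_k \in D_{\mathbb{Q}}$ with $\sum \|\tau|_{I_k}\|\Tr(r_k) < \infty$. The element $\sum 2^{-k}h_k \otimes r_k$ generates a full hereditary subalgebra of $I \otimes D_{\mathbb{Q}}$ on which $\tau \otimes \Tr$ is bounded. Apply Lemma \ref{Class} to this subalgebra and use stable isomorphism. This gives a morphism $j: I \to D \otimes \K$ with $\Tr \circ j = \tau$, whose kernel is $K$.

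\medskip
\noindent\emph{Proof of (a).} We first show that $[j]$ extends to a class on $A$. For an inclusion $B_0 \subseteq B$, let
\[ \Cone(B_0, B) = \{f \in C_0((0,1], B) : f(1) \in B_0\}. \]
By the Puppe sequence, a class on $B_0$ extends to $B$ exactly when its pullback to this cone vanishes. Since $\Cone(I,A)$ is the limit of the algebras $\Cone(I_k, A)$, Lemma \ref{Sequences}(2) reduces us to showing that $[\tau|_{I_k}]$ vanishes on $\Cone(I_k, A)$ for each $k$.

Let $q_n$ be the spectral projection of $\varphi_n(h)$ for $[1/k, \infty)$. Then $q = (q_n)$ lies in $J$ and $I_k \subseteq qMq$. By separability, we may pass to a subsequence along which $\rank q_n/\rank p_n$ is bounded and, for all $a \in I_k$,
\[ \|\varphi_n(a) - q_n\varphi_n(a)q_n\| \to 0, \qquad \frac{\operatorname{Trace}(q_n\varphi_n(a)q_n)}{\rank p_n} \to \tau(a). \]
Let $B^m$ be the algebra of pairs $(a, (x_n)_{n \geq m})$ with $a \in A$, $x_n \in M_{d_n}$ and $\|x_n - \varphi_n(a)\| \to 0$. Let $B_0^m$ consist of those pairs with $a \in I_k$ and $x_n = q_nx_nq_n$. These algebras are nuclear, and their limits over $m$ are $A$ and $I_k$.

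On $B_0^m$, the traces $\tau_n = \operatorname{Trace}(x_n)/\rank p_n$ converge weak$^*$ to the pullback of $\tau|_{I_k}$. Each $[\tau_n]$ is a multiple of the class of the $n$th coordinate representation, which extends to $B^m$. So it vanishes on $\Cone(B_0^m, B^m)$. By Lemma \ref{Closed}, so does $[\tau|_{I_k}]$. The limit of these cones is $\Cone(I_k, A)$, and a second use of Lemma \ref{Sequences}(2) shows that $[\tau|_{I_k}]$ vanishes there. Hence $[j]$ extends to $A$.

The algebra $A$ acts on the Hilbert module $\overline{j(I)(D \otimes \K)}$. By Kasparov's stabilization theorem, we obtain a morphism $\pi_0: A \to M(D \otimes \K)$ whose restriction to $I$ takes values in $D \otimes \K$ and has class $[j]$ and kernel $K$. The induced map from $A/I$ to the corona algebra is an extension. Its class is the product of $[j]$ with the class of $0 \to I \to A \to A/I \to 0$, and this product is zero since $[j]$ extends to $A$. As $\theta_I$ is absorbing, a unitary conjugate of $\pi_0 \oplus \theta_I$ agrees with $\theta_I$ modulo $D \otimes \K$. It has kernel $K$, so it is a step.

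\medskip
\noindent\emph{Proof of (b).} Suppose $(K_i, I_i)$ is a sequence of distinct jumps, none of which has a step of size less than $\varepsilon$. The lengths of the corresponding gaps tend to zero. After passing to a subsequence, we may assume that $P = \bigcap K_i \in Z$ satisfies $d(\theta_P, \theta_{I_i}) < \varepsilon/4$ for all $i$.

By (a), each jump has a step. Paired with $\theta_{I_i}$, it defines a class $y_i \in V(A/P)$ which factors through $A/K_i$. Order the indices by the positions of the jumps, and apply Lemma \ref{Sequences}(4). We obtain $w \in KK(A/P, c_0(D))$ with components $y_i'$.

If $l \succ i$, then $K_l \supseteq I_i$. So $y_i' - y_i$ factors through $A/I_i$, and is represented by a Cuntz pair $(\rho_i, \theta_{I_i})$ on that quotient. Adding $\rho_i$ to the original step gives a step $\pi_i$ for $(K_i, I_i)$ with class $y_i'$.

On the other hand, $w$ is represented by a Cuntz pair with second entry $\theta_P$. Its coordinates are pairs $(\sigma_i, \theta_P)$ with class $y_i'$, and $d(\sigma_i, \theta_P) \to 0$. Fix $i$ with $d(\sigma_i, \theta_P) < \varepsilon/4$. The pair $(\pi_i \oplus \theta_P, \theta_{I_i} \oplus \sigma_i)$ has class zero. So there is a unitary $u \in 1 + D \otimes \K$ with
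\[ d\big(\Ad u \circ (\pi_i \oplus \theta_P \oplus \theta_P),\ \theta_{I_i} \oplus \sigma_i \oplus \theta_P\big) < \varepsilon/4. \]
Replacing $\sigma_i$ by $\theta_P$, and then $\theta_P$ by $\theta_{I_i}$ on both sides, shows that $\Ad u \circ (\pi_i \oplus \theta_{I_i} \oplus \theta_{I_i})$ is a step for $(K_i, I_i)$ of size less than $\varepsilon$. This contradiction proves (b).

\medskip
\noindent\textbf{(1) implies (2).} Let $B$ be unital, simple and nuclear with a tracial state $\tau$. We construct a quasidiagonal algebra in every AF-embedding of which $B$ survives in a quotient. Put
\[ C = \{f \in C([0,1], B) : f(0) \in \mathbb{C}1\}, \qquad I = \{f \in C : f(1) = 0\}. \]
Let $\rho$ be a pure state on $C$ which vanishes on $I$. By excision \cite{AAP}, there are positive contractions $z_n \in C$ with $\rho(z_n) = 1$ and $\|z_n(f - \rho(f))z_n\| \to 0$ for all $f \in C$. Put $y_n = (z_n - 1 + 1/n)_+$. Then $y_n(1) \neq 0$, so we can choose $0 < \delta_n < 1$ with $n\delta_n < (1 - \delta_n)\tau(y_n(1))$.

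The algebra $C$ is homotopy equivalent to $\mathbb{C}$, so satisfies the UCT. By Theorem \ref{Tracial}(1), there are unital embeddings $\Phi_n: C \to D$ inducing the traces
\[ f \mapsto (1 - \delta_n)\tau(f(1)) + \delta_n\int_0^1 \tau(f(t))\,dt. \]
In the hereditary subalgebra generated by $\Phi_n(I)$, choose a projection $p_n$ so that $\|(1 - p_n)\Phi_n(f)\| \to 0$ for all $f \in I$. Then $\Tr(p_n) \leq \delta_n$. By comparison in $D$, there are partial isometries $v_{n,1}, \ldots, v_{n,n}$ with source $p_n$ and with orthogonal ranges in the hereditary subalgebra generated by $\Phi_n(y_n)$.

Identify $C$ with its image under $(\Phi_n)$ in $D_\omega$, and put $p = (p_n)$ and $v_k = (v_{n,k})_n$. Then $p$ acts as a unit on $I$, and
\[ v_k^*fv_l = \delta_{kl}\,\rho(f)p \qquad (f \in C,\ k, l \geq 1). \]
In particular, $Iv_k = 0$. Let $X$ be the closed span of $I$ and the sets $Cv_kI$. Then $X^*X \subseteq I \subseteq X$ and $XI \subseteq X$. So $J = \overline{\spn}\,XX^*$ is a $C^*$-algebra which contains $X$, is Morita equivalent to $I$, and is invariant under multiplication by $C$. Thus $C + J$ is a nuclear subalgebra of $D_\omega$. By the Choi--Effros lifting theorem, it is quasidiagonal.

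By (1), $C + J$ embeds unitally in an AF-algebra $F$. Let $t$ be a tracial state on $F$. For a contraction $f \in I$, the elements $v_kf \in J$ have orthogonal ranges and satisfy $(v_kf)^*(v_kf) = f^*f$. Hence $t(f^*f) \leq 1/n$ for every $n$. So $I$ lies in the trace-kernel of $t$, and $B = C/I$ maps unitally into a non-zero quotient of $F$. This quotient is AF, and the map is injective since $B$ is simple.
\end{proof}

\end{document}
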